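\documentclass{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\title{Knots, chaos and overtwisted discs in energy-minimizing Beltrami fields of Euclidean domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the magnetic fields which minimize the energy at fixed helicity in a bounded domain of $\R^3$. These ground states are the first eigenfields of the curl operator. We prove that a Beltrami field given near a compact set with connected complement can be approximated by ground states of domains diffeomorphic to a ball, under a condition on its eigenvalue which is also necessary. Ground states may therefore be chaotic. We also show that any container with connected boundary can be enlarged by an arbitrarily thin layer, without changing its topology, so that its ground state has vortex tubes of any prescribed link type. Finally, we construct a nowhere vanishing Beltrami field which minimizes the energy among its volume-preserving deformations and whose contact structure is overtwisted. This answers a question of Etnyre and Ghrist negatively in Euclidean space.
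\end{abstract}

\tableofcontents

\section*{Introduction}

A plasma of high conductivity can lose magnetic energy while nearly keeping its helicity. Woltjer \cite{Woltjer} and Taylor \cite{Taylor} therefore proposed to describe its relaxed state as the minimizer of the energy at fixed helicity. Such minimizers exist in every smooth bounded domain \cite{LA,CDGT}, and we call them ground states. They are Beltrami fields, that is, solutions of $\curl u=\lambda u$, so they are also steady Euler flows whose stream lines and vortex lines coincide. Since helicity is preserved by ideal motions, they solve Arnold's problem of minimizing the energy among the volume-preserving deformations of a field \cite{Arnold}.

It is natural to ask how complicated a relaxed field can be. Moffatt \cite{Moffatt} argued that relaxation should produce stable equilibria of arbitrarily complex topology, but his scenario allows for discontinuities. Smooth Beltrami fields on $\R^3$ with arbitrarily knotted and linked vortex lines and tubes were constructed by Enciso and Peralta-Salas \cite{EP12,EP15}, and fields with horseshoes by these authors and Romaniega \cite{EPR}. These fields have infinite energy. Their analogues on the torus and the sphere \cite{EPT,EPR} are obtained for large eigenvalues, and so are not ground states. One can also confine an equilibrium to a knotted tube, as in the local construction of \cite{EP15} or the recent work \cite{EPP}, but the knot is then imposed by the container. For ground states, it is known that symmetry can be broken \cite{PPP}. To our knowledge, it was open whether the ground state of a simply connected Euclidean domain can contain a prescribed link of vortex tubes.

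A second form of the question comes from contact topology. The planes orthogonal to a nowhere vanishing Beltrami field with $\lambda\ne0$ form a contact structure, and Etnyre and Ghrist \cite{EG} asked whether it must be tight when the field solves Arnold's problem. Ghrist and Komendarczyk \cite{GK} found counterexamples on products of a circle and a closed surface, for a specially chosen curved metric. Overtwisted eigenfields with higher eigenvalues are known on the round sphere \cite{PS}. We know of no earlier overtwisted minimizer for the Euclidean metric.

In this paper we answer both questions. The metric is Euclidean throughout, and the only freedom we use is the shape of the container.

\subsection*{General approach and main results}

Every compact set $K$ has a first positive curl eigenvalue $\lambda_1(K)\in(0,\infty]$, defined through the Biot--Savart operator. We prove three results.
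\begin{itemize}
\item If $K$ has connected complement and $0<\lambda<\lambda_1(K)$, every solution of $\curl v=\lambda v$ near $K$ is a $\mathcal C^k$ limit on $K$ of ground states of domains diffeomorphic to a ball. The bound on $\lambda$ is necessary. This is Theorem~\ref{th:runge}.
\item Given a container with connected boundary and a link, there is an arbitrarily thin enlargement of the container whose ground state has vortex tubes of this link type. This is Theorem~\ref{th:knots}. Chaotic ground states are given by Corollary~\ref{cor:chaos}.
\item There is a Euclidean domain with a nowhere vanishing, overtwisted solution of Arnold's problem. This is Theorem~\ref{th:ot}.
\end{itemize}

For the first two results, we enclose $K$ in a chamber $C$, and place next to it a set $G$ with a lower first eigenvalue. The ground state of $G\cup C$ vanishes on $C$. We then attach to $C$ handles of thickness $\eps$ which link $G$. They induce in the chamber a field of size $\eps^2$, whose leading term is the derivative of the ground state under this change of shape. We compute this derivative, and show that its possible values are dense among the Beltrami fields on $K$. Its small size does no harm, since field lines do not depend on the amplitude.

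The density argument is of the type introduced by Lax \cite{Lax} and Malgrange \cite{Malgrange}, and the strategy of approximating a robust local model is that of \cite{EP12,EP15}. Thin channels are a classical tool in scalar spectral problems \cite{Beale,CdV}.

\subsection*{Outline of the article}
\begin{itemize}
\item In Section~\ref{sec:def}, we define ground states of compact sets, and approximate them by ground states of smooth domains of prescribed topology.
\item In Section~\ref{sec:var}, we compute the effect of thin handles and prove the density statement.
\item In Section~\ref{sec:runge}, we prove the approximation theorem.
\item In Section~\ref{sec:knots}, we construct knotted and chaotic ground states.
\item In Section~\ref{sec:ot}, which only relies on Section~\ref{sec:def}, we construct the overtwisted minimizer.
\end{itemize}

\subsection*{Notations}
\begin{itemize}
\item A domain is a bounded connected open subset of $\R^3$ with smooth boundary. Two sets are isotopic if an orientation-preserving diffeomorphism of $\R^3$ maps one to the other.
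\item $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\R^3;\R^3)$, fields being extended by zero. The volume of $K$ is $|K|$ and its indicator function is $1_K$.
\item A $\lambda$-Beltrami field is a solution of $\curl v=\lambda v$ with $\lambda>0$ constant. It solves $\Delta v+\lambda^2v=0$, so it is analytic and satisfies interior elliptic estimates. In particular, if such fields converge weakly in $L^2$ and their constants converge, then they converge locally in every $\mathcal C^k$.
\item A vortex tube of $v$ is an embedded solid torus whose boundary is invariant under the flow of $v$.
\end{itemize}

\section{Definitions}\label{sec:def}

\subsection{Ground states}

For a compactly supported $V\in L^2$, the Biot--Savart field and the helicity are
$$
\BS V(x)=\frac1{4\pi}\int\frac{V(y)\times(x-y)}{|x-y|^3}\,dy,\qquad H(V)=\langle V,\BS V\rangle .
$$
We use the following standard properties, see \cite{CDG}. The operator $\BS$ is symmetric, and $\curl\BS V=V$ if $\Div V=0$ in $\R^3$. By Calder\'on--Zygmund theory, it maps $L^p$ fields supported in a fixed ball continuously into $W^{1,p}_{\rm loc}$, for $1<p<\infty$. It is therefore compact on $L^2$ of a ball. Schur's test and rearrangement give, for $V$ supported in $K$,
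\begin{equation}\label{eq:schur}
|H(V)|\le s(K)\|V\|^2,\qquad s(K):=\sup_x\int_K\frac{dy}{4\pi|x-y|^2}\le\Big(\frac{3|K|}{4\pi}\Big)^{1/3}.
\end{equation}

\begin{definition}
For a compact set $K\subset\R^3$, let $X(K)$ be the space of $L^2$ fields which are divergence free in $\R^3$ and vanish almost everywhere outside $K$. Let $P_K$ be the orthogonal projection onto $X(K)$, and $T_K=P_K\BS P_K$. We denote by $\mu(K)\ge0$ the top of the spectrum of this compact self-adjoint operator, and set $\lambda_1(K)=1/\mu(K)$. If $\mu(K)>0$, a ground state of $K$ is an eigenvector for $\mu(K)$. We say that $\lambda_1(K)$ is simple if this eigenspace has dimension one.
\end{definition}

Thus ground states maximize $H(V)/\|V\|^2$ on $X(K)$, and they satisfy
\begin{equation}\label{eq:weak}
\mu(K)\langle V,Y\rangle=\langle\BS V,Y\rangle\qquad\text{for all }Y\in X(K).
\end{equation}
Taking for $Y$ the curl of a test field shows that $V$ is $\lambda_1(K)$-Beltrami in the interior of $K$.

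For a domain $\Omega$, we apply these definitions to $\bar\Omega$. Then $X(\Omega)$ is the usual space of divergence free fields tangent to the boundary, its orthogonal complement in $L^2(\Omega)$ is $\nabla H^1(\Omega)$, and $\mu(\Omega)>0$. The ground states are exactly the solutions of Woltjer's problem for positive helicity, and they are smooth up to the boundary \cite{LA,CDGT}.

By a \emph{deformation} of a smooth field $u\in X(\Omega)$ we mean a push-forward $(\Psi_1)_*u$, where $\Psi_t$ is a smooth path of volume-preserving diffeomorphisms of $\bar\Omega$ starting at the identity. We recall the classical conservation laws.

\begin{lemma}\label{lem:cons}
If $w$ is a deformation of $u$, then $H(w)=H(u)$, and $\langle w-u,A\rangle=0$ for every curl free field $A\in H^1(\Omega)$.
\end{lemma}

\begin{proof}
Let $\xi_t$ generate $\Psi_t$, and $w_t=(\Psi_t)_*u$. Then $\partial_tw_t=\curl(\xi_t\times w_t)$, and $\xi_t\times w_t$ is normal to the boundary. Hence $\langle\partial_tw_t,A\rangle=\langle\xi_t\times w_t,\curl A\rangle$ for all $A\in H^1(\Omega)$. This vanishes if $\curl A=0$, and also if $A=\BS w_t$.
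\end{proof}

In particular, no deformation of a ground state has lower energy.

\subsection{From compact sets to smooth domains}

\begin{lemma}\label{lem:cont}
Let $K_n\supset K$ be compact subsets of a fixed ball with $|K_n\setminus K|\to0$. Then $T_{K_n}\to T_K$ in norm. In particular $\mu(K_n)\to\mu(K)$. If $\lambda_1(K)$ is simple, so is $\lambda_1(K_n)$ for large $n$, and every ground state of $K$ is an $L^2$ limit of ground states of $K_n$.
\end{lemma}

\begin{proof}
Let $f\in L^2$, and let $g$ be a weak limit point of $P_{K_n}f$. It is divergence free, and it vanishes outside $K$ because $|K_n\setminus K|\to0$. Since $X(K)\subset X(K_n)$, the field $f-g$ is orthogonal to $X(K)$. Thus $g=P_Kf$. Moreover $\|P_{K_n}f\|^2=\langle P_{K_n}f,f\rangle\to\|P_Kf\|^2$, so the projections converge strongly. Compactness of $\BS$ gives norm convergence of $T_{K_n}$, which implies the other statements.
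\end{proof}

The topology of a compact set can be changed at an arbitrarily small cost in volume.

\begin{lemma}\label{lem:fill}
Let $K$ be compact, $D$ a domain and $O$ a bounded open set, with $K\subset D$, $\bar D\subset O$ and $O\setminus K$ connected. For every $\eta>0$ there is a domain $\Omega$ isotopic to $D$ with $K\subset\Omega$, $\bar\Omega\subset O$ and $|\Omega\setminus K|<\eta$.
\end{lemma}

\begin{proof}
By Vitali's theorem, finitely many disjoint closed balls $b_i\subset O\setminus K$ cover $O\setminus K$ up to a set of volume less than $\eta$. As $O\setminus K$ is connected, a diffeomorphism with compact support in $O\setminus K$ sends their centers into the nonempty open set $O\setminus\bar D$. If we first contract each ball towards its center, we obtain such a diffeomorphism $\Theta$ which sends all the balls into $O\setminus\bar D$. The domain $\Omega=\Theta^{-1}(D)$ contains $K$, has closure in $O$, and meets none of the $b_i$.
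\end{proof}

If $K$ has connected complement, any open round ball $O\supset K$ has $O\setminus K$ connected. We will also use the following elementary fact.

\begin{lemma}\label{lem:nbhd}
A compact set $K$ with connected complement has arbitrarily small compact neighborhoods with connected complement.
\end{lemma}

\begin{proof}
Let $O\supset K$ be open and contained in a closed ball $B$. Cover $B\setminus O$ by finitely many open balls whose closures miss $K$. Join each of them to $\R^3\setminus B$ by a thin open neighborhood of a path, again with closure missing $K$. The union of these sets with $\R^3\setminus B$ is open and connected. Its complement is a compact neighborhood of $K$ contained in $O$.
\end{proof}

\subsection{Overtwisted discs}

If $u$ is $\lambda$-Beltrami, its dual one-form $\alpha$ satisfies $\alpha\wedge d\alpha=\lambda|u|^2dx$. The planes $u^\perp$ therefore form a contact structure where $u\ne0$. An \emph{overtwisted disc} of $u$ is an embedded closed disc on which $u$ does not vanish, and whose tangent plane equals $u^\perp$ at every boundary point. The contact structure is overtwisted if such a disc exists, and tight otherwise.

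\begin{lemma}\label{lem:gray}
Suppose a contact form $\alpha$ has an overtwisted disc $\Delta$. Every one-form sufficiently $\mathcal C^1$-close to $\alpha$ on a fixed neighborhood of $\Delta$ is contact near $\Delta$ and has an overtwisted disc.
\end{lemma}

\begin{proof}
Join the two forms by a segment, which consists of contact forms near $\Delta$. The vector field in Moser's proof of Gray's theorem \cite[Section 2.2]{Geiges} is then uniformly small. Its flow is thus defined near $\Delta$ up to time one, and carries the first contact structure to the second.
\end{proof}

\section{Variation of the ground state under thin handles}\label{sec:var}

\subsection{Two preliminary lemmas}

In this subsection, $C$ is the closure of a domain. We first construct a potential which extends a field of $C$ continuously across the boundary.

\begin{lemma}\label{lem:pot}
Let $\mu>0$, let $\zeta\in L^2$ be supported in a compact set $K'\subset\inte C$, and let $Z\in X(C)$ solve $\mu Z=T_CZ+P_C\zeta$. There is $\chi\in H^1_{\rm loc}(\R^3)$, depending linearly on $(Z,\zeta)$, such that
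$$
A:=\BS Z+\zeta-\nabla\chi
$$
equals $\mu Z$ on $C$, is continuous on $\R^3\setminus K'$, and is locally bounded there by a multiple of $\|Z\|+\|\zeta\|$. If the tangential part of $A$ vanishes on $\partial C$, then
\begin{equation}\label{eq:global}
\mu\curl Z=Z+\curl\zeta\qquad\text{in }\mathcal D'(\R^3).
\end{equation}
\end{lemma}

\begin{proof}
The Helmholtz decomposition gives $\chi\in H^1(C)$ of zero mean with $A=\mu Z$ on $C$. It solves the Neumann problem $\int_C\nabla\chi\cdot\nabla\varphi=\int_C(\BS Z+\zeta)\cdot\nabla\varphi$. Since $\BS Z\in H^1_{\rm loc}$, the function $\chi$ is $H^2$ on compact subsets of $C\setminus K'$, up to $\partial C$. Hence $Z$ is $L^6$ there, so $\BS Z\in W^{1,6}_{\rm loc}(\R^3\setminus K')$, and then $\chi$ is $W^{2,6}$ on compact subsets of $C\setminus K'$. We extend $\chi$ across $\partial C$ by a Sobolev extension operator. Then $A\in W^{1,6}_{\rm loc}(\R^3\setminus K')$, with linear bounds, which gives the first claim.

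In the interior of $C$, equation \eqref{eq:global} is the curl of $A=\mu Z$. The normal trace of $Z$ vanishes since $Z\in X(C)$. If the tangential trace vanishes too, the extension of $Z$ by zero is $W^{1,6}$ near $\partial C$, and \eqref{eq:global} holds across the boundary.
\end{proof}

We call \emph{arc} a smooth embedded curve which meets $C$ only at its two distinct endpoints, and follows the normal line near each of them. Let $\gamma_1,\dots,\gamma_m$ be disjoint arcs, parametrized by arclength $s\in[0,L_j]$, and let $a_1,\dots,a_m>0$. We prolong each arc by two short straight segments inside $C$. Let $N_j^\eps$ be the union of the closed normal discs of radius $a_j\eps$ along the prolonged arc. For small $\eps$, we set
$$
C_\eps=C\cup\bigcup_jN_j^\eps,\qquad S_j^\eps=N_j^\eps\setminus C .
$$
Near $\gamma_j$, we denote by $\tau$ the unit tangent vector, extended as a constant on each normal disc.

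\begin{lemma}\label{lem:handle}
\begin{enumerate}
\item Let $W_\eps\in X(C_\eps)$ with $\|W_\eps\|=O(\eps)$ along a sequence $\eps\to0$. After extraction, there are numbers $f_j$ such that, for every field $A$ continuous near $\gamma_j$,
$$
\eps^{-2}\int_{S_j^\eps}W_\eps\cdot A\longrightarrow f_j\int_{\gamma_j}A\cdot dl .
$$
\item There is $Y_j^\eps\in X(C_\eps)$ which equals $\tau$ on $S_j^\eps$, vanishes on $S_i^\eps$ for $i\ne j$, and satisfies $\|1_CY_j^\eps\|=o(\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, the vector measures $\eps^{-2}1_{S_j^\eps}W_\eps\,dx$ have bounded mass, and their mass within distance $\delta$ of an endpoint is $O(\sqrt\delta)$. A weak limit is thus a measure on $\gamma_j$ with no mass at the endpoints. It is divergence free in $\R^3\setminus C$. Testing this with functions which vanish on $\gamma_j$ shows that its normal components are zero. Testing with functions of $s$ then shows that it equals $f_j\tau\,ds$ for a constant $f_j$. This proves the first statement.

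For the second, we use coordinates $(s,y)$ given by a parallel normal frame. The volume element is $J\,ds\,dy$ with $J=1+O(\eps)$, and $\tau=J^{-1}\partial_s$. So $\tau$ is divergence free and tangent to the side of the tube. Let $\eta(s)$ be a cutoff equal to $1$ on $[-\sqrt\eps,L_j+\sqrt\eps]$, supported in $[-2\sqrt\eps,L_j+2\sqrt\eps]$, with $\eta'=O(\eps^{-1/2})$. The field $Y'=\eta\,\tau\,1_{N_j^\eps}$ equals $\tau$ on $S_j^\eps$, and $\|1_CY'\|=O(\eps^{5/4})$. Its divergence is supported in $\inte C$, has zero integral, and has $L^{6/5}$ norm
$$
O\big(\eps^{-1/2}(\eps^{5/2})^{5/6}\big)=O(\eps^{19/12}).
$$
Solve $\Delta\varphi=\Div Y'$ in $C$ with $\partial_n\varphi=0$. The embedding $H^1\subset L^6$ gives $\|\nabla\varphi\|_{L^2(C)}=O(\eps^{19/12})$, and we take $Y_j^\eps=Y'-1_C\nabla\varphi$.
\end{proof}

The fields $\eps^{-1}Y_j^\eps$ are bounded in $L^2$ and tend weakly to zero. Moreover, for $A$ continuous near $\gamma_j$,
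\begin{equation}\label{eq:Y}
\eps^{-2}\int_{S_j^\eps}Y_j^\eps\cdot A\longrightarrow\pi a_j^2\int_{\gamma_j}A\cdot dl .
\end{equation}

\subsection{Construction of a driving set}

\begin{definition}
Let $U$ be a bounded open set and $G\subset U$ a compact set. We say that $G$ is driving in $U$ if $U\setminus G$ is connected, $\lambda_1(G)$ is finite and simple, and the Biot--Savart field of a ground state of $G$ has nonzero circulation along some loop in $U\setminus G$.
\end{definition}

A single handle turns any container into such a set.

\begin{proposition}\label{prop:driver}
Let $D$ be a domain with connected boundary, and $U=\{x:\dist(x,D)<\delta\}$ with $\delta$ so small that $U\setminus D$ is a collar of $\partial D$. There is a set $G$, made of $\bar D$ and one thin handle, which is driving in $U$.
\end{proposition}

\begin{proof}
Let $\mu=\mu(D)$, and let $\mathcal E$ be the corresponding eigenspace of $T_D$. For $u\in\mathcal E$, let $A_u$ be given by Lemma~\ref{lem:pot} with $C=\bar D$, $Z=u$, $\zeta=0$ and $K'=\emptyset$. Fix a unit vector $u_*\in\mathcal E$. The tangential part of $A_{u_*}$ is not identically zero on $\partial D$. Otherwise, by \eqref{eq:global}, $u_*$ would be analytic on $\R^3$ and compactly supported. By pushing a short boundary curve outwards, we find an arc $\gamma\subset U$ for which the linear form
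$$
e(u)=\int_\gamma A_u\cdot dl,\qquad u\in\mathcal E,
$$
satisfies $e(u_*)>0$. Let $D_\eps=\bar D\cup S^\eps$ be obtained by attaching a handle of radius $\eps$ along $\gamma$, and $\mu_\eps=\mu(D_\eps)$. The set $U\setminus D_\eps$ is connected for small $\eps$. Since divergence free fields are orthogonal to gradients,
\begin{equation}\label{eq:split}
\langle\BS u,Y\rangle=\mu\langle u,Y\rangle+\int_{S^\eps}A_u\cdot Y\qquad(u\in\mathcal E,\ Y\in X(D_\eps)).
\end{equation}

We first bound $\mu_\eps$ from below. With $Y^\eps$ as in Lemma~\ref{lem:handle}, equations \eqref{eq:Y} and \eqref{eq:split} give, for a constant $c_1$ and fixed $t>0$,
$$
H(u_*+tY^\eps)-\mu\|u_*+tY^\eps\|^2\ge\eps^2\big(2\pi t\,e(u_*)-c_1t^2+o(1)\big).
$$
Choosing $t$ small, we get $\mu_\eps-\mu\ge c_2\eps^2$ with $c_2>0$.

Now let $V_\eps$ be any unit ground states of $D_\eps$ along a sequence $\eps\to0$. Write $V_\eps=u_\eps+W_\eps$ with $u_\eps\in\mathcal E$ and $W_\eps\perp\mathcal E$. Testing \eqref{eq:weak} with $W_\eps$ and using \eqref{eq:split}, we find
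$$
\mu_\eps\|W_\eps\|^2-\langle T_{D_\eps}W_\eps,W_\eps\rangle=\int_{S^\eps}A_{u_\eps}\cdot W_\eps=O(\eps)\|W_\eps\| .
$$
The spectrum of $T_D$ on $\mathcal E^\perp$ lies strictly below $\mu$, and $T_{D_\eps}\to T_D$. Hence $\|W_\eps\|=O(\eps)$. Testing with $u\in\mathcal E$ instead gives
$$
(\mu_\eps-\mu)\langle u_\eps,u\rangle=\int_{S^\eps}A_u\cdot W_\eps=O(\eps^2)\|u\|.
$$
After extraction, $u_\eps$ converges to a unit vector $V\in\mathcal E$, the ratio $\eps^{-2}(\mu_\eps-\mu)$ converges to some $\nu\ge c_2$, and Lemma~\ref{lem:handle} provides a number $f$ with
$$
\nu\langle V,u\rangle=f\,e(u)\qquad\text{for all }u\in\mathcal E .
$$
Thus $f\ne0$, and $V$ is one of the two unit vectors of $\mathcal E$ orthogonal to $\ker e$. Two orthogonal sequences of ground states cannot both have such limits. So $\lambda_1(D_\eps)$ is simple for small $\eps$.

Finally, consider the normal circles of a small fixed radius around the points $\gamma(s)$, for $s$ in an interval away from the endpoints. The circulation $\Phi_\eps$ of $\BS V_\eps$ is the same along all of them. By Stokes' theorem it equals the flux of $V_\eps$ through the corresponding disc, for almost every $s$. Averaging with a smooth weight $\omega(s)$ of integral one gives
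$$
\Phi_\eps=\int_{S^\eps}W_\eps\cdot\omega(s)\nabla s=\eps^2(f+o(1)).
$$
This is nonzero for small $\eps$ in our sequence, and we take $G=D_\eps$.
\end{proof}

\subsection{The derivative in the chamber}\label{sub:chamber}

For the rest of this section we fix the following data.
\begin{itemize}
\item $G$ is driving in $U$, with unit ground state $V_0$. We write $\mu=\mu(G)$ and $\lambda=1/\mu$.
\item The chamber $C$ is isotopic to a closed ball and satisfies $\mu(C)<\mu$. It lies in an open round ball $B$ with $\bar B\subset U\setminus G$.
\item $K'\subset\inte C$ is compact with connected complement.
\end{itemize}

For $V\in X(G)$, the field $\BS V$ is the gradient in $B$ of a function $\xi_V$ vanishing at the center. Fix $\theta\in\mathcal C^\infty_c(B)$ equal to $1$ near $C$, and set
$$
b[V]=\BS V-\nabla(\theta\xi_V).
$$
This field vanishes near $C$ and is curl free outside $G$. It depends continuously on $V$, locally uniformly outside $G$. In particular $\BS V$ is orthogonal to $X(C)$, so that $T_{G\cup C}=T_G+T_C$. Hence $\lambda_1(G\cup C)=\lambda$ is simple, with ground state $V_0$.

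For $\zeta\in L^2(K')$, let $Z_\zeta=(\mu-T_C)^{-1}P_C\zeta$, and let $A_\zeta$ be given by Lemma~\ref{lem:pot}. This field is curl free on the simply connected set $\R^3\setminus C$, and continuous up to its boundary. For $p,q\in\partial C$, we may therefore define $w_{p,q}\in L^2(K')$ by
$$
\langle w_{p,q},\zeta\rangle=\int_p^qA_\zeta\cdot dl,
$$
the integral being taken along any path outside $\inte C$. By the bound in Lemma~\ref{lem:pot}, $w_{p,q}$ depends continuously on $(p,q)$.

Let $\gamma_j\subset U\setminus G$ be disjoint arcs from $p_j$ to $q_j$, and let $C_\eps$ be the chamber with the corresponding handles. By Lemma~\ref{lem:cont}, $\lambda_1(G\cup C_\eps)$ is simple for small $\eps$, and there are unit ground states $V_\eps$ of $G\cup C_\eps$ converging to $V_0$.

\begin{proposition}\label{prop:derivative}
Let $e_j=\int_{\gamma_j}b[V_0]\cdot dl$. As $\eps\to0$, we have
$$
\eps^{-2}V_\eps\rightharpoonup\sum_{j=1}^m\frac{\pi\lambda a_j^2e_j}{L_j}\,w_{p_j,q_j}\qquad\text{weakly in }L^2(K').
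$$
\end{proposition}

\begin{proof}
Let $\mu_\eps=\mu(G\cup C_\eps)$. As $G$ and $C_\eps$ are disjoint compact sets, $W_\eps=1_{C_\eps}V_\eps$ belongs to $X(C_\eps)$ and $1_GV_\eps$ to $X(G)$. Set $b_\eps=b[1_GV_\eps]$. Then \eqref{eq:weak} gives
\begin{equation}\label{eq:chamber}
\mu_\eps\langle W_\eps,Y\rangle-\langle\BS W_\eps,Y\rangle=\langle b_\eps,Y\rangle\qquad\text{for all }Y\in X(C_\eps).
\end{equation}
The fields $b_\eps$ vanish on $C$ and converge uniformly to $b[V_0]$ near the arcs. Since $\mu_\eps-\mu(C_\eps)\to\mu-\mu(C)>0$, the choice $Y=W_\eps$ gives $\|W_\eps\|=O(\eps)$. Testing \eqref{eq:weak} with $V_0$ then yields
$$
(\mu_\eps-\mu)\langle V_\eps,V_0\rangle=\langle W_\eps,b[V_0]\rangle=O(\eps^2),
$$
so that $\mu_\eps-\mu=O(\eps^2)$.

Let $f_j$ be given by Lemma~\ref{lem:handle} along a subsequence. To identify it, we take $Y=Y_j^\eps$ in \eqref{eq:chamber} and divide by $\eps^2$. The first term tends to $\mu f_jL_j$. The second tends to zero, because $\eps^{-1}W_\eps$ is bounded, $\eps^{-1}Y_j^\eps\rightharpoonup0$ and $\BS$ is compact. The right-hand side tends to $\pi a_j^2e_j$ by \eqref{eq:Y}. Thus $f_j=\pi\lambda a_j^2e_j/L_j$, independently of the subsequence.

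Finally, let $\zeta\in L^2(K')$. The choice $Y=Z_\zeta$ in \eqref{eq:chamber} gives $\langle W_\eps,\BS Z_\zeta\rangle=\mu_\eps\langle W_\eps,Z_\zeta\rangle$. Since $W_\eps$ is orthogonal to gradients and $A_\zeta=\mu Z_\zeta$ on $C$,
$$
\langle W_\eps,\zeta\rangle=\langle W_\eps,A_\zeta\rangle-\langle W_\eps,\BS Z_\zeta\rangle
=\sum_j\int_{S_j^\eps}W_\eps\cdot A_\zeta+(\mu-\mu_\eps)\langle W_\eps,Z_\zeta\rangle .
$$
The last term is $O(\eps^3)$. After division by $\eps^2$, the sum tends to $\sum_jf_j\langle w_{p_j,q_j},\zeta\rangle$.
\end{proof}

We now show that these derivatives approximate every Beltrami field.

\begin{proposition}\label{prop:dense}
If $v$ is $\lambda$-Beltrami in a neighborhood of $K'$, then $v$ belongs to the closed linear span of the fields $w_{p,q}$ in $L^2(K')$.
\end{proposition}

\begin{proof}
Let $\zeta\in L^2(K')$ be orthogonal to all the $w_{p,q}$. We have to show that $\langle\zeta,v\rangle=0$. The integral of $A_\zeta$ along every curve of $\partial C$ is zero, so its tangential part vanishes and $Z_\zeta$ satisfies \eqref{eq:global}. Hence $Z_\zeta$ is $\lambda$-Beltrami on the connected open set $\R^3\setminus K'$. It is analytic there and vanishes outside $C$, so it is supported in $K'$. We may therefore test \eqref{eq:global} with $v$, multiplied by a cutoff equal to $1$ near $K'$. This gives
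$$
0=\langle Z_\zeta,\mu\curl v-v\rangle=\langle\zeta,\curl v\rangle=\lambda\langle\zeta,v\rangle ,
$$
as required.
\end{proof}

\section{The approximation theorem}\label{sec:runge}

The purpose of this section is to prove the following result.

\begin{theorem}\label{th:runge}
Let $K\subset\R^3$ be compact with connected complement, let $0<\lambda<\lambda_1(K)$, and let $v$ be $\lambda$-Beltrami in a neighborhood of $K$. Let $D$ be any domain, for instance a ball. For all $k\in\N$ and $\delta>0$, there is a domain $\Omega\supset K$ isotopic to $D$ such that $\lambda_1(\Omega)=\lambda$ is simple, and a ground state $u$ of $\Omega$ with
$$
\|u-v\|_{\mathcal C^k(K)}<\delta .
$$
\end{theorem}

\begin{remark}
The condition on $\lambda$ is necessary, since every domain $\Omega\supset K$ has $\lambda_1(\Omega)<\lambda_1(K)$. Indeed $X(K)\subset X(\Omega)$. In case of equality, a ground state of $K$ would be a ground state of $\Omega$, hence analytic in $\Omega$, while vanishing on $\Omega\setminus K$. By \eqref{eq:schur}, the condition holds as soon as $\lambda^3|K|<4\pi/3$.
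\end{remark}

We first solve the problem among compact sets.

\begin{proposition}\label{prop:core}
Let $G$, $U$, $C$ and $\lambda$ be as in Section~\ref{sub:chamber}. Let $K\subset\inte C$ be compact with connected complement, and let $v$ be $\lambda$-Beltrami near $K$. There is a compact neighborhood $K''\subset\inte C$ of $K$ with the following property. For all $k$ and $\delta>0$, there is a compact set $F$ with $G\cup C\subset F\subset U$ such that $U\setminus F$ is connected, $\lambda_1(F)$ is simple, $|\lambda_1(F)-\lambda|<\delta$, and some ground state $V$ of $F$ satisfies $\|V-v\|_{\mathcal C^k(K'')}<\delta$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:nbhd}, $K$ has a compact neighborhood $K'\subset\inte C$ with connected complement, near which $v$ is defined. Let $K''\subset\inte K'$ be a smaller compact neighborhood. By Proposition~\ref{prop:dense}, there are finite sums
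$$
w=\sum_{j=1}^mc_jw_{p_j,q_j},\qquad c_j\ne0,
$$
arbitrarily close to $v$ in $L^2(K')$. By continuity, we may assume that the $2m$ endpoints are distinct.

The set $U\setminus(G\cup C)$ is connected. It contains a loop along which the curl free field $b[V_0]$ has nonzero circulation, because $G$ is driving and loops can be pushed off the ball $C$. Join $p_j$ to $q_j$ in this set, and insert the loop many times, in one direction or the other. We obtain a path $\gamma_j$ for which $e_j$ is nonzero and has the sign of $c_j$. By general position, these paths can be deformed into disjoint arcs, and this does not change the $e_j$. We choose the radii by
$$
a_j^2=\frac{c_jL_j}{\pi\lambda e_j}.
$$

By Proposition~\ref{prop:derivative}, $\eps^{-2}V_\eps$ converges weakly to $w$ on $K'$. These fields are Beltrami in $\inte K'$, with constants tending to $\lambda$. So the convergence holds in $\mathcal C^k(K'')$, and $w$ is $\lambda$-Beltrami in $\inte K'$. Interior estimates bound $\|w-v\|_{\mathcal C^k(K'')}$ by a fixed multiple of $\|w-v\|_{L^2(K')}$. It thus suffices to take $w$ close to $v$, and then $F=G\cup C_\eps$ and $V=\eps^{-2}V_\eps$ with $\eps$ small. Removing thin tubes around disjoint arcs does not disconnect $U\setminus(G\cup C)$.
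\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:runge}]
We apply Lemma~\ref{lem:fill} to $K$ and two concentric round balls. By Lemma~\ref{lem:cont}, this gives a set $C$ isotopic to a closed ball, with $K\subset\inte C$ and $\mu(C)<1/\lambda$. Let $B\supset C$ be an open round ball.

Proposition~\ref{prop:driver} provides a driving set $G$ which is a round ball with one handle. Since $\mu(tG)=t\mu(G)$, we may dilate it so that $\lambda_1(G)=\lambda$, and translate it away from $\bar B$. It is then driving in a large round ball $U\supset\bar B$. Let $F$ and $V$ be given by Proposition~\ref{prop:core}, with a tolerance $\delta'>0$.

The complement of $F$ is connected. After a translation and a dilation, $D$ contains $F$. By Lemmas~\ref{lem:fill} and~\ref{lem:cont}, there are domains $\Omega_n\supset F$ isotopic to $D$, with simple first eigenvalues tending to $\lambda_1(F)$, and ground states $u_n\to V$ in $L^2$. These fields are Beltrami in $\inte C$, so they converge in $\mathcal C^k(K'')$.

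Set $t=\lambda_1(\Omega_n)/\lambda$, $\Omega=t\Omega_n$ and $u(x)=u_n(x/t)$. Then $\lambda_1(\Omega)=\lambda$, and $u$ is a ground state of $\Omega$. If $\delta'$ is small and $n$ is large, $t$ is so close to $1$ that $t^{-1}K\subset K''$ and $\|u-v\|_{\mathcal C^k(K)}<\delta$.
\end{proof}

\section{Knotted and chaotic ground states}\label{sec:knots}

We now show that knotted ground states occur arbitrarily close to a given container.

\begin{theorem}\label{th:knots}
Let $D$ be a domain with connected boundary, $\mathcal L$ a finite link, and $\delta>0$. There is a domain $\Omega$ isotopic to $D$, with
$$
\bar D\subset\Omega\subset\{x:\dist(x,D)<\delta\},
$$
such that $\lambda_1(\Omega)$ is simple and the ground state of $\Omega$ has a family of vortex tubes isotopic to a tubular neighborhood of $\mathcal L$. This ground state also has an overtwisted disc.
\end{theorem}

The local model for the tubes is the following result of Enciso and Peralta-Salas. See \cite[Theorem 1.1]{EP15}, and \cite[Sections 2 and 7]{EP15} for the value of the constant and the persistence.

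\begin{theorem}[\cite{EP15}]\label{th:EP}
Let $\mathcal L$ be a finite link in the open unit ball. For arbitrarily small $\rho>0$, there is a $\rho^3$-Beltrami field on $\R^3$ having, in the unit ball, vortex tubes isotopic to a tubular neighborhood of $\mathcal L$. For some $k$, every divergence free field sufficiently $\mathcal C^k$-close to it on the closed unit ball has vortex tubes isotopic to these.
\end{theorem}

For the disc we use axisymmetric fields. In cylindrical coordinates $(r,\phi,z)$, a direct computation shows that
\begin{equation}\label{eq:GS}
u_\psi=\frac1r\big(-\psi_z\,e_r+\lambda\psi\,e_\phi+\psi_r\,e_z\big)\ \text{ is $\lambda$-Beltrami if }\ \psi_{rr}-\frac{\psi_r}r+\psi_{zz}+\lambda^2\psi=0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:knots}]
We may decrease $\delta$. Let $U$ and $G$ be given by Proposition~\ref{prop:driver}, and $\lambda=\lambda_1(G)$. Let $C\subset U\setminus G$ be a closed round ball of radius less than $1/\lambda$, so that $\mu(C)<1/\lambda$ by \eqref{eq:schur}. Let $K=K_1\cup K_2$ be the union of two disjoint closed balls in $\inte C$.

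If we shrink the field of Theorem~\ref{th:EP} by the factor $\rho^3/\lambda$, it becomes $\lambda$-Beltrami. For $\rho$ small, a translation puts the image of the unit ball inside $K_1$. This defines $v$ near $K_1$.

Near $K_2$, in coordinates based at its center, we take $v=u_\psi$ with
$$
\psi=rJ_1(\beta r)\cosh\big(z\sqrt{\beta^2-\lambda^2}\big),\qquad\beta>\lambda .
$$
This field is smooth. Its $e_\phi$ and $e_z$ components are positive multiples of the Bessel functions $J_1(\beta r)$ and $J_0(\beta r)$, which have no common zero. Let $j_1$ be the first positive zero of $J_1$. The field is vertical along the boundary of the disc $\{z=0,\ \beta r\le j_1\}$, which is therefore overtwisted. For large $\beta$, this disc lies in $\inte K_2$.

Let $F$ be given by Proposition~\ref{prop:core}. It lies in $D'=\{x:\dist(x,D)<\delta'\}$ for some $\delta'<\delta$, and $D'$ is isotopic to $D$. We apply Lemma~\ref{lem:fill} to $F\subset D'\subset U$, and then Lemma~\ref{lem:cont}. We obtain domains $\Omega$ isotopic to $D$, with $\bar D\subset\Omega\subset U$ and $\lambda_1(\Omega)$ simple, having ground states as close to $v$ in $\mathcal C^k(K)$ as we wish. Theorem~\ref{th:EP} and Lemma~\ref{lem:gray} conclude the proof.
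\end{proof}

\begin{corollary}\label{cor:chaos}
For every finite link $\mathcal L$, there is a domain isotopic to a ball whose first eigenvalue is simple, and whose ground state has both a horseshoe and vortex tubes of link type $\mathcal L$. In particular, its flow has positive topological entropy.
\end{corollary}

\begin{proof}
By \cite[Section 5]{EPR}, there is a $1$-Beltrami field on $\R^3$ with a horseshoe, hence with a hyperbolic periodic orbit and a transverse homoclinic orbit. The union of these two orbits is compact and has zero two-dimensional Hausdorff measure, so its complement is connected. By Lemma~\ref{lem:nbhd}, it has a compact neighborhood $K_0$ with connected complement and $|K_0|<1$. By the Birkhoff--Smale theorem, $\inte K_0$ contains a horseshoe, which persists under $\mathcal C^1$-small perturbations \cite{KH}. Far from $K_0$, we add a ball $K_1$ of volume less than $1$ carrying the rescaled field of Theorem~\ref{th:EP}. Since $|K_0\cup K_1|<4\pi/3$, Theorem~\ref{th:runge} applies to $K_0\cup K_1$ with $\lambda=1$.
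\end{proof}

\section{A nowhere vanishing overtwisted minimizer}\label{sec:ot}

The ground states of Theorem~\ref{th:knots} may have zeros, whereas the question of Etnyre and Ghrist concerns nowhere vanishing fields. We answer it by a separate construction. As in \cite{GK}, the overtwisted disc comes from a nodal curve of a circle-invariant solution.

\begin{theorem}\label{th:ot}
There are a domain $\Omega\subset\R^3$ and a smooth Beltrami field $u$ on $\bar\Omega$, tangent to the boundary, with the following properties.
\begin{enumerate}
\item $u$ vanishes nowhere on $\bar\Omega$, and has an overtwisted disc contained in $\Omega$.
\item Every deformation $w$ of $u$ satisfies $\|w\|^2\ge\|u\|^2+\frac12\|w-u\|^2$.
\end{enumerate}
\end{theorem}

We start from a periodic cylinder with a ring removed. With $r^2=x^2+y^2$, let
$$
M=\big(\{r\le1\}\times\R/\Z\big)\setminus\big\{(r-\tfrac12)^2+z^2<\tfrac1{16}\big\},\qquad g_\kappa=dx^2+dy^2+(1+\kappa x)^2dz^2,
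$$
where $0\le\kappa\le1/2$. When $\kappa=2\pi/N$, the map
$$
(x,y,z)\mapsto\big((\kappa^{-1}+x)\cos\kappa z,\ y,\ (\kappa^{-1}+x)\sin\kappa z\big)
$$
is an orientation-preserving isometry from the cover of $(M,g_\kappa)$ with $z\in\R/N\Z$ onto the closure of a Euclidean domain $\Omega_N$. This domain is a solid torus of revolution with $N$ small rings removed.

\begin{lemma}\label{lem:flat}
For every sufficiently small $\lambda>0$, the flat manifold $(M,g_0)$ has a smooth nowhere vanishing $\lambda$-Beltrami field $u_0$, tangent to the boundary, with an overtwisted disc in the interior.
\end{lemma}

\begin{proof}
We use \eqref{eq:GS} with $\psi=r^2f(r,z)$. The equation becomes
$$
f_{rr}+\frac3rf_r+f_{zz}+\lambda^2f=0 .
$$
This is the Helmholtz equation on the compact five-dimensional manifold obtained from $M$ by reading $r$ as the radius in $\R^4$. We impose $f=1$ for $r=1$, and $f=-\sigma/r^2$ on the boundary of the ring. For small $\lambda$, this Dirichlet problem has a unique solution, which depends continuously on $(\lambda,\sigma)$ in $\mathcal C^1$. By uniqueness, it is a smooth function of $(r^2,z)$, even in $z$. The corresponding field
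$$
u_0=-f_z\,(x,y,0)+\lambda f\,(-y,x,0)+(2f+rf_r)\,e_z
$$
is smooth. It is tangent to $\partial M$, because $\psi$ is constant on each boundary component.

For $\lambda=\sigma=0$, the maximum principle gives $f>0$ away from the boundary of the ring, and Hopf's lemma gives $\nabla f\ne0$ on that boundary. Hence $f$ and $\nabla f$ have no common zero, and $f>0$ on the axis. Both properties persist for small $\lambda,\sigma>0$, and they imply that $u_0$ has no zero. Indeed, on the axis $u_0=2fe_z$. Off the axis, the $e_\phi$ component is nonzero where $f\ne0$, and $\nabla\psi=r^2\nabla f\ne0$ where $f=0$.

Since $f(0,0)>0>f(1/4,0)$, there is $r_0\in(0,1/4)$ with $f(r_0,0)=0$. By evenness, $f_z(r_0,0)=0$. So $u_0$ is vertical along the boundary of the disc $\{z=0,\ r\le r_0\}$, which is overtwisted.
\end{proof}

\begin{lemma}\label{lem:bend}
If $\lambda>0$ is sufficiently small, there are $\lambda$-Beltrami fields $u_\kappa$ on $(M,g_\kappa)$, tangent to the boundary, which converge to $u_0$ in $\mathcal C^\infty(M)$ as $\kappa\to0$.
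\end{lemma}

\begin{proof}
We use Hodge theory on manifolds with boundary \cite[Chapters 2 and 3]{Schwarz}, all operations referring to $g_\kappa$. Let $V$ be divergence free and tangent to $\partial M$. As $M$ is diffeomorphic to the closure of a Euclidean domain, $H_2(M)$ is generated by the boundary components. So the flux two-form of $V$ is exact. Let $R_\kappa V$ be the field of least $L^2$ norm whose curl is $V$. It is characterized by being orthogonal to all curl free fields. In particular it is divergence free and tangent, and
$$
\|R_\kappa V\|_{H^{m+1}}\le c_m\|V\|_{H^m}\qquad(m\ge0).
$$
The constants can be chosen independent of $\kappa$. For the $L^2$ norm of $R_\kappa V$, this follows from the minimizing property, since the metrics are uniformly equivalent. The higher norms are then controlled by the elliptic estimates for the div--curl system, which are uniform in this compact family of metrics.

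The field $h_0=u_0-\lambda R_0u_0$ is harmonic for $g_0$, that is, curl free, divergence free and tangent. Let $h_\kappa$ be the harmonic field of $g_\kappa$ in the same cohomology class. Its dual form differs from that of $h_0$ by the differential of the solution of a Neumann problem whose data are $O(\kappa)$. Thus $h_\kappa\to h_0$ in $\mathcal C^\infty$.

If $\lambda c_0<1/2$, a Neumann series solves
$$
u_\kappa=h_\kappa+\lambda R_\kappa u_\kappa
$$
among divergence free tangent fields, and then $\curl u_\kappa=\lambda u_\kappa$. By induction on $m$, these solutions are bounded in every $H^m$. Let $\tilde u$ be a limit point as $\kappa\to0$. For the metric $g_0$, the field $\tilde u-h_0$ has curl $\lambda\tilde u$ and is orthogonal to all curl free fields. Hence $\tilde u=h_0+\lambda R_0\tilde u$, and $\tilde u=u_0$ by uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ot}]
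The domain $\Omega_N$ lies within distance $1$ of a circle. Its intersection with any ball of radius $\varrho$ therefore has volume at most $c\min(\varrho^3,\varrho)$, with $c$ independent of $N$. It follows that the constant $s(\bar\Omega_N)$ in \eqref{eq:schur} is bounded by some $s_0$ independent of $N$.

Fix $\lambda\le1/(2s_0)$ small enough for Lemmas~\ref{lem:flat} and~\ref{lem:bend}. For $N$ large and $\kappa=2\pi/N$, the field $u_\kappa$ has no zero, and it has an interior overtwisted disc by Lemma~\ref{lem:gray}. Its lift $u$ to $\Omega=\Omega_N$ satisfies the first statement.

Let $w=u+d$ be a deformation of $u$. The field $u-\lambda\BS u$ is curl free in $\Omega$. Lemma~\ref{lem:cons} thus gives
$$
\langle u,d\rangle=\lambda\langle\BS u,d\rangle,\qquad 2\langle\BS u,d\rangle+H(d)=0 .
$$
Consequently
$$
\|w\|^2-\|u\|^2=\|d\|^2-\lambda H(d)\ge(1-\lambda s_0)\|d\|^2\ge\tfrac12\|d\|^2 ,
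$$
which is the second statement.
\end{proof}

\section{Conclusion and perspectives}

\paragraph{Conclusion}
Near a compact set with connected complement, ground states of Euclidean domains are dense among all Beltrami fields whose constant satisfies the necessary bound. Energy minimization at fixed helicity therefore excludes neither knotted vortex tubes nor horseshoes, even in a simply connected container. Energy minimization among volume-preserving deformations does not force tightness, even for nowhere vanishing fields and the Euclidean metric.

\paragraph{Perspectives}
The containers of Theorem~\ref{th:knots} are close to the given one in distance, but we do not control their curvature, and the knotted tubes lie in a region where the field is weak. We do not know whether every link occurs in the ground state of a convex domain. Nor do our results settle Moffatt's problem in a container which is fixed exactly.

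The domain of Theorem~\ref{th:ot} has several boundary components, and the proof of minimality uses the conservation of the fluxes as well as that of the helicity. It would be interesting to know whether a solid torus can have a nowhere vanishing overtwisted ground state.

\end{document}
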